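# Linear Complementarity with M-Matrices in Near-linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that solves linear complementarity problems with M-matrices, including box-constrained ones, in $(m+n)\operatorname{polylog}(nUR/\varepsilon)$ time. Here $m$ is the number of nonzero entries, $U$ bounds the entries, $R$ bounds the solution, and $\varepsilon$ is the permitted perturbation of the right-hand side. The matrix need not be symmetric or diagonally dominant, and no condition number enters the bound. This gives near-linear time algorithms for optimal stopping of Markov chains, for Dynkin games, and for clearing financial networks. For nonsymmetric matrices, the best previous high-accuracy bound we know of is $\tilde O(m\sqrt n)$, and it requires the matrix to be well conditioned.

We show that well-conditioned instances need only polylogarithmically many linear solves. We reduce all other instances to these by adapting the negative-weight shortest path algorithm of Bernstein, Nanongkai and Wulff-Nilsen from minima over paths to sums over walks.

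## 1 Introduction

Let $A$ be a nonnegative $n\times n$ matrix with $m$ nonzero entries and spectral radius $\rho(A)\le 1$. Then $I-A$ is an *M-matrix*, and every M-matrix is a positive multiple of one of this form. The *linear complementarity problem* (LCP) asks for a row vector $x$ with $x\ge0$ and $x(I-A)+q\ge 0$ such that, in each coordinate, one of the two inequalities is tight. Equivalently,
$$x=\max(0,\;xA-q).$$
The box-constrained version replaces the maximum by clipping each coordinate to an interval. These equations describe discretized obstacle problems [CPS92], optimal stopping and its two-player version [Dyn69], and the clearing of debts among banks [EN01].

The classical algorithm of Chandrasekaran [Cha70] grows the support of $x$ and solves up to $n$ linear systems. Pang [Pan79] treated upper bounds, and policy iteration takes $O(n)$ linear solves with one obstacle and $O(n^2)$ with two [BMZ09]. Interior point methods take $\tilde O(\sqrt n)$ iterations [KMY89]. With fast solvers for directed Laplacians and M-matrices [CKP+16, CKK+18, AJSS19], this gives $m\sqrt n\operatorname{polylog}(n\kappa/\varepsilon)$ time. The condition number $\kappa$ can be $2^{\Omega(n)}$ even when $A$ has entries in $\{0,1\}$.

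More is known for symmetric matrices. Chen, Peng and Wang [CPW21] obtained near-linear time for undirected Laplacians. Vladu [Vla25] obtained $\tilde O(n^{1/3})$ iterations for symmetric M-matrices; see also the recent work on parallel M-matrix scaling [LST26]. Two questions remain.

1. *Can the nonsymmetric problem be solved in near-linear time, even in the special case of optimal stopping?*
2. *Can the dependence on the condition number be removed?*

### 1.1 Our Result

We answer both questions affirmatively, for a wider class of equations. Call a coordinatewise map $f=(f_v)_v$ a *response* if each $f_v:\mathbb R\to\mathbb R$ is nondecreasing, 1-Lipschitz and bounded. We count arithmetic operations, comparisons and evaluations of the $f_v$.

**Theorem 1.1.** *Let $U,R\ge1\ge\varepsilon>0$. Let $A$ be nonnegative, with entries at most $U$ and $\rho(A)\le1$, and let $f$ be a response with values in $[-R,R]$. There is a randomized algorithm that, with high probability, runs in $(m+n)\operatorname{polylog}(nUR/\varepsilon)$ time and returns vectors $x,e$ with*
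$$x=f(xA+e),\qquad \|e\|_\infty\le\varepsilon .$$

Thus $x$ exactly solves a slightly perturbed instance. If $\rho(A)<1$, its distance from the unperturbed solution is entrywise at most $|e|(I-A)^{-1}$ (Lemma 2.2).

**Corollary 1.2.** *With high probability:*

1. *Suppose $\rho(A)<1$ and the LCP solution has entries at most $R$. In the time of Theorem 1.1 we can compute the exact solution for some $q'$ with $q\le q'\le q+\varepsilon$. The same holds for box constraints inside $[-R,R]$, where $\rho(A)\le1$ suffices.*
2. *Consider an optimal stopping problem or a Dynkin game on a Markov chain with $m$ transitions, discount factor $\beta<1$, and payoffs bounded by $R$. All values can be computed to within $\varepsilon$ in $(m+n)\operatorname{polylog}\frac{nR}{\varepsilon(1-\beta)}$ time.*
3. *Consider an Eisenberg–Noe network with $m$ liabilities, each bank owing at most $R$ in total. In $(m+n)\operatorname{polylog}(nR/\varepsilon)$ time we can compute an exact clearing vector for outside assets that are raised by at most $\varepsilon$.*

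We have not optimized the logarithmic factors. Like the linear solver we call, our algorithm is analyzed in exact arithmetic, and we make no claim about bit complexity.

### 1.2 Techniques

**Well-conditioned instances.** Suppose the column sums of $A$ are at most $1-\alpha$. We halve the uncertainty about the solution by solving one problem with the fixed box $[-1,1]$. We solve that problem by tightening a polynomial penalty. A maximum principle shows that both the motion of the solution and the error of a Newton step are controlled in $\ell_\infty$, so $O(\log^2(1/\alpha))$ linear solves suffice. Penalty methods for obstacle problems are classical, and $\ell_\infty$-stable Newton steps were used for matrix scaling in [CMTV17].

**Entries above one as negative edges.** The general problem is inherently sequential, unless $\mathsf P=\mathsf{NC}$. Indeed, the gates $\operatorname{clip}_{[0,1]}(4a+4b-6)$ and $\operatorname{clip}_{[0,1]}(4a+4b-2)$ compute AND and OR despite small perturbations, so Theorem 1.1 evaluates monotone circuits. We therefore need an order in which to process the coordinates, although the graph of $A$ may be strongly connected.

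A price function supplies this order, and we compute it by the method of Bernstein, Nanongkai and Wulff-Nilsen [BNW22]. Think of $-\log A(u,v)$ as an edge length. Diagonal scalings then play the role of price functions, and $\rho(A)\le1$ replaces the absence of negative cycles. The key idea of [BNW22] is that inside a piece of low diameter no path can be very negative, because the short way back would close a negative cycle. This survives for sums over walks, and it halves the logarithm of the largest entry of the inverse at each level of a recursion.

**Decomposing for walks.** A walk may cross an edge many times, so we use overlapping pieces in place of cut edges. Overlap was used for shortest paths by Li [Li25] and by Haeupler, Jiang and Saranurak [HJS25]. Our construction takes light and heavy vertices and geometric radii from [BNW22], and the binary search over prefixes of centers from [ABC+24]. Distances defined by the inverse matrix, and low-diameter covers for them, were used for symmetric linear systems by Farfan, Ghadiri and Yang [FGY25]. Appendix A follows the decreasing-threshold approach of [GNY25, FGY25].

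## 2 Preliminaries

Vectors are row vectors indexed by an $n$-element set $V$. Inequalities, products and powers of vectors are entrywise, and logarithms are binary. Throughout,
$$\delta=\frac{\varepsilon}{4nUR},\qquad T=\frac4\delta,\qquad N=\Big\lceil \frac{c_0n^3UR}{\varepsilon}\Big\rceil,\qquad\lambda=\lceil\log N\rceil,$$
where $c_0$ is a large constant. The notation $\tilde O$ hides powers of $\lambda$.

The *volume* $\operatorname{vol}(v)$ is one plus the number of nonzeros in row $v$ and column $v$ of the input matrix. It extends additively to sets. We have $4\operatorname{vol}(V)\le N$ and $nT\le N$.

Each randomized step below fails with probability at most $N^{-c}$, for a constant $c$ of our choice. There are $N^{O(1)}$ such steps, so we assume that none fails.

For a nonnegative matrix $B$, the *weight* of a walk is the product of the entries along it; a single vertex has weight 1. If $\rho(B)<1$, let $G_B=(I-B)^{-1}$. Then $G_B(u,v)$ is the total weight of the walks from $u$ to $v$. We call $B$ *$K$-bounded* if $\rho(B)<1$ and every entry of $G_B$ is at most $K$. This property passes to the transpose, to principal submatrices $B[X]$, and to entrywise smaller nonnegative matrices.

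**Lemma 2.1.** *For $G=G_B$, we have $G(s,u)G(u,v)\le G(u,u)G(s,v)$ and $G(u,u)\le1/(1-\rho(B))$.*

*Proof.* Let $F$ be the weight of the walks from $s$ that end at their first visit to $u$. Then $G(s,u)=F\,G(u,u)$ and $F\,G(u,v)\le G(s,v)$. For the second claim, $B^k(u,u)^j\le B^{kj}(u,u)$ for all $j$, so $B^k(u,u)\le\rho(B)^k$. ∎

**Lemma 2.2 (comparison).** *If $\rho(B)<1$ and $f$ is a response, then $x=f(xB)$ has a unique solution $x^*$. Every $x$ satisfies $|x-x^*|\le|x-f(xB)|\,G_B$. If $x\le f(xB)$ then $x\le x^*$, and likewise with both inequalities reversed.*

*Proof.* Brouwer's theorem gives existence. We have $|x-x^*|\le|x-f(xB)|+|x-x^*|B$. Rearranging and multiplying by $G_B\ge0$ gives the error bound and uniqueness. If $x\le f(xB)$, then $(x-x^*)^+\le(x-x^*)^+B$, which forces $(x-x^*)^+=0$. The reverse case is symmetric. ∎

### 2.1 Price Functions

A *price function* is a positive vector $\phi$. Put $B^\phi(u,v)=\phi(u)B(u,v)/\phi(v)$. Then
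$$G_{B^\phi}(u,v)=\phi(u)G_B(u,v)/\phi(v),$$
so the diagonal of $G_B$ is unchanged.

**Lemma 2.3.** *Suppose the diagonal of $G_B$ is at most $T/2$. Let $g=\mathbf 1G_B$ and $g/2\le\phi\le g$. Then $B^\phi$ is $T$-bounded.*

*Proof.* Summing Lemma 2.1 over $s$ gives $g(u)G_B(u,v)\le(T/2)g(v)$. ∎

### 2.2 Sweeps and Pushes

A *sweep* is a sequence $(C_1,\dots,C_k)$ of vertex sets, called *blocks*, which may overlap. It *covers* a walk if the walk's vertex sequence can be cut into $k$ consecutive, possibly empty, parts with the $i$-th part inside $C_i$. The *leak* of a sweep is the total weight of the walks it does not cover. A sweep has *weak diameter* $D$ for $B$ if $G_B(u,v)\ge2^{-D}$ whenever $u$ and $v$ share a block.

A *push* at a block $C$ updates a pair of vectors $(x,r)$ with $r\ge0$. Let $z^*=r|_C\,G_{B[C]}$, and choose $z$ with $0\le z\le z^*$. Add $z$ to $x$, set $r$ to zero on $C$, and add $zB$ to $r$ outside $C$. The push is *exact* if $z=z^*$.

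**Lemma 2.4.**

1. *A push increases neither $rG_B$ nor $x+rG_B$. It decreases the latter by at most $(z^*-z)G_B$.*
2. *Starting from $(0,\mathbf 1)$, exact pushes along a sweep make $x(v)$ the total weight of the covered walks ending at $v$.*
3. *If $B$ is $T$-bounded and a sweep has leak $\eta$, then its $k$-fold repetition has leak at most $\eta^kn^2T$.*

*Proof.* (1) An exact push subtracts $z^*(I-B)$ from $r$, so it preserves $x+rG_B$. Using $z$ in place of $z^*$ only lowers $x$ and $r$. The loss is at most $(z^*-z)(I+BG_B)=(z^*-z)G_B$.

(2) A walk is covered exactly when the greedy cutting, which makes each part as long as possible, consumes all of it. By induction on $i$, after $i$ pushes $x$ counts the walks consumed entirely by the first $i$ blocks, and $r$ counts those consumed except for their last vertex.

(3) Split an uncovered walk at the last vertex of its shortest prefix that one copy fails to cover. The rest of the walk, starting at that vertex, is not covered by $k-1$ copies. Apply induction, noting that all walks together weigh at most $n^2T$. ∎

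## 3 The Framework

Every matrix below is indexed by some $X\subseteq V$, and its support is contained in that of the input matrix.

### 3.1 Basic Subroutines

Our only black box is the M-matrix solver of Ahmadinejad, Jambulapati, Saberi and Sidford, run with the near-linear time solver of [CKK+18].

**Lemma 3.1 (LinSolve; [AJSS19, Theorem 2], [CKK+18]).** *Given a $K$-bounded matrix $B$, a vector $b$ and $\zeta\in(0,1)$, one can compute $x$ with $\|x-bG_B\|_\infty\le\zeta\|b\|_\infty$ in $\operatorname{vol}(X)\operatorname{polylog}(NK/\zeta)$ time.*

The cited theorem bounds the expected $\ell_2$ residual. Its time is polylogarithmic in the accuracy and in $\|G_B\|_1,\|G_B\|_\infty\le nK$. The form above follows by raising the accuracy by a polynomial factor, checking the residual, and repeating $O(\lambda)$ times. Small instances are solved by elimination.

The next subroutine settles the well-conditioned case.

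**Lemma 3.2 (BoundedFix; Section 6).** *Given a $K$-bounded matrix $B$, a response $f$ with values in $[-R,R]$, and $\zeta\in(0,1)$, one can compute the solution of $x=f(xB)$ to within $\zeta$ in every coordinate in $\operatorname{vol}(X)\operatorname{polylog}(NK/\zeta)$ time.*

The last two subroutines take the places of Dijkstra's algorithm and of low-diameter decomposition in [BNW22].

**Lemma 3.3 (Propagate; Appendix A).** *Given a $T$-bounded matrix $P$, a vector $b\ge0$ and $\xi\in(0,1)$, one can compute $x$ with $(1-\xi)bG_P\le x\le bG_P$ in $\operatorname{vol}(X)\operatorname{polylog}(N/\xi)$ time.*

**Lemma 3.4 (Decompose; Section 7).** *There are constants $c_1,c_2$ with the following property. Given a $T$-bounded matrix $P$ and an integer $h$ with $c_1\lambda\le h\le N^2$, one can compute in $\tilde O(\operatorname{vol}(X))$ time a sweep with*

- *leak at most $2^{-h}$,*
- *weak diameter $c_2h\lambda^3$, and*
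- *total block volume at most $(1+\frac1{4\lambda})\operatorname{vol}(X)$.*

Propagate calls Decompose only with $h=O(\lambda)$, and in that case Decompose uses only LinSolve. So the two lemmas are not circular.

### 3.2 The Interface of the Two Main Algorithms

The outer algorithm, FixMain, is the algorithm of Theorem 1.1. It obtains its price function from repeated calls to the following.

**Theorem 3.5 (ScaleDown).** *Let $P$ be a $T$-bounded matrix on $V$ and let $1<\theta\le N^2$. Put $M=\theta P$ and $Q=\theta^2P$. Suppose $\rho(Q)<1$ and the diagonal of $G_Q$ is at most $T/2$. Then in $\tilde O(m+n)$ time one can compute a price function $\psi$ such that $M^\psi$ is $T$-bounded.*

## 4 Algorithm ScaleDown (Theorem 3.5)

### 4.1 Overview

The recursive procedure $\operatorname{ScaleDown}(X,\Delta)$ requires that $Q[X]$ be $2^\Delta$-bounded. It returns $\psi$ with $g/2\le\psi\le g$, where $g=\mathbf 1G_{M[X]}$. By Lemma 2.3, $M[X]^\psi$ is then $T$-bounded. Let $c_3$ be a large constant.

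- **Base case.** If $\Delta\le c_3\lambda^4$, compute $g$ to within $1/4$ by LinSolve, subtract $1/4$, and return the result.
- **Phase 0.** Decompose $P[X]$ with $h=\lfloor\Delta/(4c_2\lambda^3)\rfloor$.
- **Phase 1.** For each block $C$, compute $\psi_C=\operatorname{ScaleDown}(C,\Delta/2)$.
- **Phase 2.** Start from $(x,r)=(0,\mathbf 1)$. Push with the matrix $M[X]$ along $k=\lceil2\Delta/h\rceil$ repetitions of the sweep, and return $x$. Compute each push at a block $C$ by running Propagate on $M[C]^{\psi_C}$ with $\xi=1/(4kN)$.

The three matrices have different roles. We decompose $P$, since it is already bounded. We sum walks in $M$. The slack between $M$ and $Q$ shows that the walks we miss are negligible.

### 4.2 Full Analysis

**Initial call.** The entries of $Q$ are at most $a=\theta^2T$. Loop erasure writes each walk as a simple path with a closed walk inserted at each of its vertices. Hence every entry of $G_Q$ is at most $(2naT)^n$. So we may start with $X=V$ and some $\Delta_0=O(n\lambda)\le N^2$.

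**Base case.** The matrix $M[X]$ is $2^\Delta$-bounded and $\Delta=O(\lambda^4)$, so LinSolve takes $\tilde O(\operatorname{vol}(X))$ time. The output lies in $[g-\frac12,g]$, and $g\ge1$.

Now let $\Delta>c_3\lambda^4$. Then $h\ge c_1\lambda$, the weak diameter is at most $\Delta/4$, and $k=O(\lambda^3)$.

**Lemma 4.1.** *For every block $C$, the matrix $Q[C]$ is $2^{\Delta/2}$-bounded.*

*Proof.* Write $G=G_{Q[X]}$ and let $u,v\in C$. Since $Q\ge P$, the diameter bound gives $G(v,u)\ge2^{-\Delta/4}$. Lemma 2.1 gives $G(u,v)G(v,u)\le G(v,v)G(u,u)\le T^2$. Thus
$$G_{Q[C]}(u,v)\le G(u,v)\le T^22^{\Delta/4}\le2^{\Delta/2}.\qquad∎$$

So the recursive calls are valid, and each $M[C]^{\psi_C}$ is $T$-bounded. Propagate therefore computes every push with relative error $\xi$, because
$$r|_C\,G_{M[C]}=\psi_C\cdot\big((r|_C/\psi_C)\,G_{M[C]^{\psi_C}}\big).$$

**Lemma 4.2.** *The walks in $X$ that the repeated sweep does not cover have total $M$-weight at most $1/4$.*

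*Proof.* Their $P$-weight is at most $2^{-hk}n^2T\le2^{-2\Delta}n^2T$, by Lemma 2.4(3). Their $Q$-weight is at most $n^22^\Delta$. The $M$-weight of a walk is the geometric mean of its $P$-weight and its $Q$-weight. By Cauchy–Schwarz, the total is at most $n^2\sqrt T\,2^{-\Delta/2}\le1/4$. ∎

By Lemma 2.4(2), exact pushes would return a vector between $g-\frac14$ and $g$. Pushes are linear and monotone, so after $j$ approximate pushes both $x$ and $r$ lie between $(1-\xi)^j$ and $1$ times their exact values. There are at most $kN$ pushes. Hence the output is at least $\frac34(g-\frac14)\ge g/2$ and at most $g$.

**Running time.** Apart from recursion, a call takes $\tilde O(\operatorname{vol}(X))$ time. There are at most $2\lambda+1$ levels, and the total volume grows by a factor of at most $1+\frac1{4\lambda}$ per level. So each level has volume at most $2\operatorname{vol}(V)$. This proves Theorem 3.5. ∎

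## 5 Algorithm FixMain (Theorem 1.1)

We work with the slightly damped matrix $\hat A=A/(1+\delta)^2$.

**Step 1: prices.** Let $Q_0=A/(1+\delta)$, $\theta_i=(1+\delta)^{2^i}$ and $P_i=Q_0/\theta_i$. Note that $P_0=\hat A$. By Lemma 2.1, the diagonal of $G_{Q_0}$ is at most $(1+\delta)/\delta\le T/2$.

Let $\ell$ be the least index with $\theta_\ell\ge4nU$. Then $\ell=O(\lambda)$ and $\theta_\ell\le N^2$. The matrix $P_\ell$ is $T$-bounded, since its column sums are at most $1/4$.

Start with $\phi=\mathbf 1$. For $i=\ell-1,\dots,0$, apply Theorem 3.5 with $P=P_{i+1}^\phi$ and $\theta=\theta_i$, and multiply $\phi$ by the result. The hypotheses hold because $\theta P=P_i^\phi$ and $\theta^2P=Q_0^\phi$. At the end $\hat A^\phi$ is $T$-bounded, so
$$\hat A(u,v)\le G_{\hat A}(u,v)\le T\phi(v)/\phi(u).\tag{1}$$

**Step 2: bands.** Put $\Lambda=N^4$ and $\zeta=N^{-8}$. Define *bands* and *windows* by
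$$V_i=\{v:\Lambda^i\le\phi(v)<\Lambda^{i+1}\},\qquad W_i=V_i\cup V_{i+1}\cup V_{i+2}.$$
Each factor of $\phi$ lies in $[\frac12,n2^{\Delta_0}]$. Thus only $\tilde O(n)$ indices $i$ are relevant, and the bands can be found by binary search.

Start with the zero vector and process the windows in increasing order. At window $i$, hold the coordinates outside $W_i$ at their current values and solve the equations $x(v)=f_v((x\hat A)(v))$ for $v\in W_i$. The fixed coordinates only shift the argument of each $f_v$. By (1), $\hat A[W_i]$ is $T\Lambda^3$-bounded, so we can use BoundedFix with accuracy $\zeta$. Clip the result to $[-R,R]$, which cannot increase its error.

Let $x_i$ be the vector after window $i$, and let $\tilde x$ be the final vector. Each vertex lies in three windows, so Step 2 takes $\tilde O(m+n)$ time.

**Lemma 5.1.** $\|\tilde x-f(\tilde x\hat A)\|_\infty\le6/N$.

*Proof.* Call $|x-f(x\hat A)|$ the *residual* of $x$. On $W_i$, the residual of $x_i$ is at most $(1+nU)\zeta\le N\zeta$.

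We first show that window $i+1$ barely changes the band $V_{i+1}$. Regard $x_i$ as a candidate solution for that window. Its residual is at most $N\zeta$ on $V_{i+1}\cup V_{i+2}$. It is at most $R$ on $V_{i+3}$, where $x_i$ is still zero. For $v\in V_{i+1}$, inequality (1) bounds $G_{\hat A}(u,v)$ by $T\Lambda$ when $u\in V_{i+1}\cup V_{i+2}$, and by $T/\Lambda$ when $u\in V_{i+3}$. Lemma 2.2 now gives
$$|x_{i+1}(v)-x_i(v)|\le\zeta+nT\Lambda\cdot N\zeta+nRT/\Lambda\le2N^2\Lambda\zeta+N^2/\Lambda .$$

Next take $v\in V_i$. The vector $\tilde x$ agrees with $x_i$ on all bands up to $V_i$, and with $x_{i+1}$ on $V_{i+1}$. At a vertex $u$ in a higher band it differs from $x_i$ by at most $2R$, and there $\hat A(u,v)\le T/\Lambda$. So the residual of $\tilde x$ at $v$ is at most
$$N\zeta+nU\big(2N^2\Lambda\zeta+N^2/\Lambda\big)+2RnT/\Lambda\;\le\;3N^3\Lambda\zeta+3N^3/\Lambda\;=\;6/N.\qquad∎$$

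**Step 3: output.** Return $x=f(\tilde x\hat A)$ and $e=\tilde x\hat A-xA$. Then $x=f(xA+e)$. Since $e=(\tilde x-x)\hat A+x(\hat A-A)$, we have $\|e\|_\infty\le6nU/N+2\delta nUR\le\varepsilon$. This proves Theorem 1.1. ∎

## 6 Algorithm BoundedFix (Lemma 3.2)

### 6.1 Reduction to a Fixed Box

Use LinSolve to compute $y$ within $1/(4nK)$ of $\mathbf 1G_B$. Since the entries of $B$ are at most $K$, we get $y(I-B)\ge\frac12$ and $\frac12\le y\le2nK$. Hence $P=B^y$ has column sums at most $1-\alpha$, where $\alpha=1/(4nK)$.

Divide the unknown vector by $y$ and replace $f_v(t)$ by $f_v(y(v)t)/y(v)$. This is again a response, with values in $[-2R,2R]$. It therefore suffices to solve $x=f(xP)$ to within $\zeta/(2nK)$. Let $x^*$ be the solution.

**Lemma 6.1.** *Suppose $\|x^*-\tilde x\|_\infty\le2\sigma$. Let $r=(f(\tilde xP)-\tilde x)/\sigma$ and $q=r+\mathbf 1P-\mathbf 1$, and let $z$ solve*
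$$z=\operatorname{clip}_{[-1,1]}(zP+q).\tag{2}$$
*Then $\|x^*-(\tilde x+\sigma z)\|_\infty\le\sigma$.*

*Proof.* Put $w=(x^*-\tilde x)/\sigma$, so that $|w|\le2$. Each coordinate of $w-r=(f(x^*P)-f(\tilde xP))/\sigma$ lies between $0$ and the same coordinate of $wP$. Writing $w=w^+-w^-$, we obtain
$$w^+\le\operatorname{clip}_{[0,2]}(w^+P+r),\qquad w^-\le\operatorname{clip}_{[0,2]}(w^-P-r).$$
On the other hand, (2) gives
$$\mathbf 1+z=\operatorname{clip}_{[0,2]}\big((\mathbf 1+z)P+r\big),$$
$$\mathbf 1-z=\operatorname{clip}_{[0,2]}\big((\mathbf 1-z)P-r+2(\mathbf 1-\mathbf 1P)\big)\ge\operatorname{clip}_{[0,2]}\big((\mathbf 1-z)P-r\big).$$
Lemma 2.2 yields $w^+\le\mathbf 1+z$ and $w^-\le\mathbf 1-z$. Thus $|w-z|\le1$. ∎

Solving (2) to within $1/2$ therefore reduces the error bound from $2\sigma$ to $3\sigma/2$. Starting from $\tilde x=0$ and $\sigma=R$, we need $O(\log(nKR/\zeta))$ such rounds.

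### 6.2 Solving the Box Problem

**Lemma 6.2.** *Equation (2) can be solved to within $1/2$ using $O(\log^2(1/\alpha))$ calls to LinSolve.*

*Proof.* Since $|zP|\le1$, clipping $q$ to $[-2,2]$ does not change $z$. So assume $|q|\le2$.

Let $L=I-P$. The column sums give the following *maximum principle*: if a vector $w$ attains its maximum $\gamma>0$ at $v$, then $(wL)(v)\ge\alpha\gamma$. Applying this to $\pm w$ shows that, for every diagonal matrix $S\ge0$,
$$|b(v)|\le c\,(\alpha+S(v,v))\ \text{ for all }v\quad\Longrightarrow\quad\|b(L+S)^{-1}\|_\infty\le c.\tag{3}$$

Choose an odd integer $p=O(\log(1/\alpha))$ with $p\ge5$, $(3/4)^p\le\alpha/4$ and $p2^{1-p}\le\alpha/4$. For $t\ge1$, let $z_t$ solve
$$z_tL+(z_t/t)^p=q.$$
The inverse of $a\mapsto a+(a/t)^p$ is 1-Lipschitz, so $z_t$ exists and is unique by the contraction principle. We establish four facts.

*(a) The solution is small.* Apply the maximum principle at a coordinate of largest absolute value. This gives $\|z_t\|_\infty\le\min(2/\alpha,\,2^{1/p}t)$.

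*(b) The solution moves slowly.* Suppose $z_t-z_{t'}$ attains its maximum $\gamma>0$ at $v$. The maximum principle gives $(z_t(v)/t)^p<(z_{t'}(v)/t')^p$. Hence $\gamma<(t-t')z_{t'}(v)/t'\le2|t-t'|$, using (a). By symmetry, $\|z_t-z_{t'}\|_\infty\le2|t-t'|$.

*(c) The endpoint is close to $z$.* Suppose $z_1-z$ attains its maximum $\gamma>1/4$ at $v$. If $z(v)=1$, then $z_1(v)>5/4>2^{1/p}$, contradicting (a). Otherwise (2) gives $(zL-q)(v)\ge0$, so
$$-z_1(v)^p=(z_1L-q)(v)\ge\alpha\gamma>\alpha/4.$$
But $z_1(v)>-3/4$, so $-z_1(v)^p\le(3/4)^p\le\alpha/4$, a contradiction. By symmetry, $\|z_1-z\|_\infty\le1/4$.

*(d) Newton steps contract.* Let $s(a)=pa^{p-1}/t^p$ and $\eta=t/(80p)$. We claim that
$$|a-a'|\le\eta\quad\Longrightarrow\quad|s(a')-s(a)|\le(\alpha+s(a))/4.\tag{4}$$
If $|a|\ge t/4$, this follows from $|a'/a-1|\le1/(20p)$. Otherwise $|a|,|a'|\le t/2$, and both slopes lie in $[0,p2^{1-p}]\subseteq[0,\alpha/4]$.

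Now suppose $\|\tilde z-z_t\|_\infty\le\eta$. Put $S=\operatorname{diag}(s(\tilde z))$ and $F=\tilde zL+(\tilde z/t)^p-q$. By the mean value theorem, $F=(\tilde z-z_t)(L+\bar S)$, where $\bar S$ is a diagonal matrix of slopes at intermediate points. Therefore
$$\tilde z-F(L+S)^{-1}-z_t=(\tilde z-z_t)(S-\bar S)(L+S)^{-1}.$$
By (3) and (4), this vector has norm at most $\eta/4$.

The matrix $P(I+S)^{-1}$ is $(1/\alpha)$-bounded, and $\|F\|_\infty\le\alpha^{-O(1)}$. So one call to LinSolve, with accuracy $\alpha^{O(1)}$, computes the Newton step to within $\eta/4$. The new error is at most $\eta/2$.

*The algorithm.* We maintain the invariant $\|\tilde z-z_t\|_\infty\le t/(80p)$. By (a), it holds initially for $t=160p/\alpha$ and $\tilde z=0$. In each iteration we take one Newton step and replace $t$ by $t'=\max\big(1,(1-\frac1{400p})t\big)$. By (b) and (d), the new error is at most
$$\frac t{160p}+\frac t{200p}\le\frac{t'}{80p}.$$
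After $O(p\log(p/\alpha))$ iterations we reach $t=1$. Then (c) gives $\|\tilde z-z\|_\infty\le1/2$. ∎

Lemmas 6.1 and 6.2 prove Lemma 3.2.

## 7 Algorithm for Low-Diameter Decomposition (Lemma 3.4)

The algorithm is recursive. In a call on a set $X$, define
$$d(u,v)=\log\big(T/G_{P[X]}(u,v)\big)\in[0,\infty].$$
Lemma 2.1 gives the triangle inequality, and $d(v,v)\le\log T\le h$. Let $B^+(s,\ell)=\{v\in X:d(s,v)\le\ell\}$ and $B^-(s,\ell)=\{v\in X:d(v,s)\le\ell\}$.

**Approximate balls.** Given centers $s$ with integer radii $\ell_s$, we can find a set $Z$ with
$$\textstyle\bigcup_sB^+(s,\ell_s)\subseteq Z\subseteq\bigcup_sB^+(s,\ell_s+h).\tag{5}$$
To do so, estimate $y(v)=\sum_s2^{\ell_s}G_{P[X]}(s,v)/T$ to within $(1+y(v))/4$, and keep the vertices whose estimate is at least $1/2$. A vertex in the left-hand union has $y\ge1$ and is kept. A kept vertex has $y\ge1/5$, so $d(s,v)\le\ell_s+\log(5n)$ for some $s$.

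When $h=O(\lambda)$, all our radii are polylogarithmic and LinSolve supplies the estimate. Otherwise we use Propagate. In both cases the time is $\tilde O(\operatorname{vol}(X))$. Transposing gives the same for in-balls.

**Parameters.** Let $H=2+\lceil\log_{10/9}N\rceil$, $\gamma=1/(8\lambda H)$ and $p=\gamma/32$. Put $k^*=\lceil\ln(8N)/p\rceil$ and $\ell^*=h(k^*+5)=O(h\lambda^3)$. Let $\nu(Y)=\operatorname{vol}(Y)/\operatorname{vol}(X)$.

**Phase 1: marking.** Sample $\Theta(\lambda)$ vertices independently from $\nu$, and compute an approximate in-ball of radius $\ell^*$ around each. Call $v$ *out-light* if it lies in at most 60% of these balls. Define *in-light* symmetrically, and call $v$ *heavy* if it is neither. Chernoff bounds give, with high probability:

- every out-light $v$ has $\nu(B^+(v,\ell^*))\le0.7$, and every in-light $v$ has $\nu(B^-(v,\ell^*))\le0.7$;
- every heavy $v$ has $\nu(B^+(v,\ell^*+h))>0.5$ and $\nu(B^-(v,\ell^*+h))>0.5$.

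The out-ball of one heavy vertex thus meets the in-ball of any other. So $d(u,v)\le2(\ell^*+h)$ for all heavy $u,v$.

**Phase 2: carving.** List the out-light vertices in any order. Give each an independent radius $\ell_s=h(1+k_s)$, where $\Pr[k_s\ge j]=(1-p)^j$ for integers $j\ge0$. Let $Z_j$ be the set (5) for the first $j$ centers, with $Z_0=\emptyset$.

If the whole list gives a set of measure below $0.1$, select the whole list and call it *exhausted*. Otherwise use binary search to find $j$ with $\nu(Z_{j-1})<0.1\le\nu(Z_j)$, and select the first $j$ centers.

Let $Z^+$ be the set already computed for the selected centers. Let $Y^+\supseteq Z^+$ be the set (5) for the same centers with radii $\ell_s+3h$. Construct $Z^-\subseteq Y^-$ symmetrically from the in-light vertices. Put
$$X_1=Y^-,\qquad X_2=X\setminus(Z^-\cup Z^+),\qquad X_3=Y^+\setminus Z^-.$$
Repeat Phase 2 with fresh radii until all $k_s\le k^*$ and
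$$\nu(X_1)\le0.9,\qquad\nu(X_3)\le0.9,\qquad\nu(X_1)+\nu(X_2)+\nu(X_3)\le1+\gamma.\tag{6}$$

**Phase 3: recursion.** Output the sweeps for $X_1$, $X_2$ and $X_3$, in this order, omitting empty sets. If both lists were exhausted, then $X_2$ contains only heavy vertices, and its sweep is the single block $X_2$. Otherwise $\nu(X_2)\le0.9$, and we recurse on $X_2$. We always recurse on $X_1$ and $X_3$.

**Lemma 7.1.** *Each attempt at Phase 2 succeeds with probability at least $1/2$.*

*Proof.* Call $v$ *out-bad* if the first center $s$ in the full list with $d(s,v)\le\ell_s+4h$ exists and has $d(s,v)>\ell_s$. Since the radii are independent and memoryless, this has probability at most $1-(1-p)^4\le4p$. Define *in-bad* symmetrically.

By Markov's inequality, with probability at least $3/4$ the measures of the two bad sets sum to at most $\gamma$. With probability at least $3/4$, all $k_s\le k^*$. Assume both events.

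For every prefix of the list, a vertex in $\bigcup_sB^+(s,\ell_s+4h)$ is either out-bad or in $\bigcup_sB^+(s,\ell_s)$. Hence $Y^+\setminus Z^+$ consists of out-bad vertices, and likewise $Y^-\setminus Z^-$ consists of in-bad vertices. This gives the last inequality in (6).

If the list is exhausted, then $\nu(Y^+)\le0.1+\gamma$. Otherwise $Y^+$ lies in the union of $Z_{j-1}$, the out-bad vertices, and the radius-$\ell^*$ ball of the $j$-th center. So $\nu(Y^+)\le0.1+\gamma+0.7\le0.9$. The same holds for $Y^-$. ∎

**Volume, time and diameter.** The recursion has at most $H$ levels. By (6), the volume of each level, and of the final sweep, is at most $(1+\gamma)^H\le1+\frac1{4\lambda}$ times the initial volume. Each call computes $O(\lambda^2)$ approximate balls with high probability, which gives the running time. Every block consists of heavy vertices of some call. Since $T\ge1$ and $G_{P[X]}\le G_P$ on $X$, the weak diameter is $2(\ell^*+h)=O(h\lambda^3)$.

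**Leak.** Call a walk inside $X$ *forbidden* if it goes from $Z^+$ to $X\setminus Y^+$, or from $X\setminus Y^-$ to $Z^-$. By (5) and the triangle inequality, its endpoints satisfy $d(u,v)>2h$. So the forbidden walks of one call weigh at most $2n^2T2^{-2h}$ in total.

Consider a walk in $X$ with no forbidden subwalk. Remove its longest prefix inside $Y^-=X_1$. The remainder starts outside $Y^-$, so it never visits $Z^-$. Next remove the longest prefix that avoids $Z^+$; this prefix lies in $X_2$. What is left starts in $Z^+$, so it stays in $Y^+\setminus Z^-=X_3$. By induction, a walk is covered unless it has a subwalk that is forbidden in some call.

There are at most $NH$ calls. Allowing an arbitrary prefix and suffix around a forbidden subwalk multiplies the weight by at most $(nT)^2$. The leak is therefore $N^{O(1)}2^{-2h}\le2^{-h}$, if $c_1$ is large enough. This proves Lemma 3.4. ∎

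## Appendix A. Proof of Lemma 3.3 (Propagate)

Write $G=G_P$ and $g=bG$. Compute a sweep $(C_1,\dots,C_k)$ with $h=\lceil c_1\lambda\rceil$. Its weak diameter is $D=O(\lambda^4)$ and its leak is at most $1/4$. In particular, every vertex lies in some block. Put $J=\lceil D+\log(16N^5/\xi)\rceil$.

**The algorithm.** Start from $(x,r)=(0,b)$ and run rounds until $r=0$. Then return $x$.

At the start of a round, fix its *scale* $\mu=\|r\|_\infty$. During the round, call $v$ *hot* while $r(v)\ge\mu/(4N^2)$. Go through the blocks in order, and *visit* a block if it contains a hot vertex when its turn comes.

- On each of the first $J$ visits to a block, push at it with $\max(0,z^*-2^{-J}\mu)\le z\le z^*$.
- On each later visit, only set the hot entries of $r$ in the block to zero.

Since $rG$ never increases, $\|r\|_\infty\le nT\mu\le N\mu$ throughout the round. So we can obtain $z$ from LinSolve by subtracting its error bound and taking the positive part.

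**The scale halves in every round.** Let $w_i(v)$ be the weight of the walks from $v$ that $(C_{i+1},\dots,C_k)$ does not cover. Then $\sum_vw_0(v)\le1/4$, $w_k\ge1$ and $w_i\le N$. Outside $C_i$ we have $w_{i-1}=w_i$. For $v\in C_i$, greedy cutting gives
$$w_{i-1}(v)=\sum_{v'\in C_i}\ \sum_{u\notin C_i}G_{P[C_i]}(v,v')\,P(v',u)\,w_i(u).$$
Thus, if we push at $C_i$, the new value of $\langle r,w_i\rangle$ is at most the old value of $\langle r,w_{i-1}\rangle$. If we do not push, no hot entry is left in $C_i$, and the increase is at most $|C_i|\mu/(4N)$. Since $\sum_i|C_i|\le N$, the round ends with
$$\|r\|_\infty\le\langle r,w_k\rangle\le\mu/4+\mu/4.$$

**Accuracy.** The vector $x+rG$ starts at $g$ and never increases. Let $\mu_C$ be the scale at the first visit to a block $C$. The scale at its $j$-th visit is at most $2^{1-j}\mu_C$. By Lemma 2.4(1), all visits to $C$ together decrease $x+rG$ by at most $4N2^{-J}\mu_C\,\mathbf 1_CG$.

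At the first visit, some vertex of $C$ is hot. Since $g\ge rG$, the diameter bound gives $g(v)\ge2^{-D}\mu_C/(4N^2)$ for every $v\in C$. Lemma 2.1 gives $g(v)G(v,u)\le Tg(u)$. Summing over all blocks, the total loss is at most $16N^52^{D-J}g\le\xi g$.

**Running time.** Each block is pushed at most $J$ times. This bounds the cost of the pushes, and it shows that entries of $r$ increase $O(J\operatorname{vol}(X))$ times in total.

Keep $r$ in a heap. Keep the hot vertices in a second heap, keyed by the next block that contains them, which we find by binary search. A vertex enters the second heap either after an increase or at the start of a round. In the latter case its entry is set to zero during that round. Every round sets at least one positive entry to zero. So the number of rounds and the number of heap operations are both $O(J\operatorname{vol}(X))$. ∎

## Appendix B. Proof of Corollary 1.2

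(1) For a box, let $f_v(t)$ be $t-q(v)-\varepsilon/2$ clipped to the interval of $v$, and apply Theorem 1.1 with accuracy $\varepsilon/2$. The output solves the problem with $q'=q+\varepsilon/2-e$.

For the LCP, use the box $[0,R]$. The true solution satisfies $x^*\ge\operatorname{clip}_{[0,R]}(x^*A-q')$, so $x\le x^*$ by Lemma 2.2. Then $xA-q'\le x^*A-q\le x^*\le R$. The upper bound is therefore inactive, and $x$ solves the LCP for $q'$.

(2) The value of a Dynkin game satisfies $x=\operatorname{clip}_{[a,b]}(xA+c)$. Here $A$ is $\beta$ times the transposed transition matrix, $a\le b$ are the stopping payoffs, and $c$ is the running reward. Optimal stopping is the case $b=R/(1-\beta)$. Since $\mathbf 1G_A=\mathbf 1/(1-\beta)$, Lemma 2.2 shows that accuracy $\varepsilon(1-\beta)$ in Theorem 1.1 suffices.

(3) A clearing vector satisfies $x=\operatorname{clip}_{[0,\bar p]}(x\Pi+a)$. Here $\bar p$ lists the total liabilities, $a\ge0$ lists the outside assets, and $\Pi$ is the matrix of relative liabilities. Its row sums are at most 1, so $\rho(\Pi)\le1$. Apply Theorem 1.1 with assets $a+\varepsilon/2$ and accuracy $\varepsilon/2$. ∎
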